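\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[The specific heat of a planar ferromagnet]{The specific heat of a planar Ising ferromagnet is at most logarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
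We prove that the energy of a ferromagnetic Ising model with bounded couplings on a planar graph with $n$ edges has variance $O(n\log n)$, and that the energy per edge is a log-Lipschitz function of the temperature, uniformly over all such models. Nothing is assumed about periodicity, degrees or disorder. Onsager's logarithmic singularity is therefore the strongest that a planar ferromagnet can have.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{planar ferromagnet} is a pair $(G,J)$ consisting of a finite loopless planar graph $G=(V,E)$ and coupling constants $J:E\to\R_{>0}$. For $\sigma\in\{\pm1\}^V$, let $\sigma_e$ be the product of the spins at the two ends of $e$. The Ising measure gives $\sigma$ the probability $Z^{-1}\exp(\sum_eJ_e\sigma_e)$. We write $n:=|E|$ and
\[
s_e:=\sech(2J_e),\qquad c_e:=\tanh(2J_e).
\]
The letter $C$ always denotes an absolute constant.

The numbers $s_e,c_e$ are the weights of a dimer model on a bipartite graph $G^\square$ \cite{FW,Dub,BdT}. For graphs in a torus, George \cite{Geo} determined the spectral data of these dimer models and anticipated applications to statistical mechanics. The first thing that the spectral curve determines is the free energy, which up to elementary terms is the Mahler measure of its equation \cite{KOS}. The critical point is where the curve meets the unit torus in a real node \cite{Li,CDC}, and for the square lattice this node produces Onsager's logarithmic divergence of the specific heat \cite{Ons}. This description treats one period at a time. It gives no control as the period and the genus grow, and so it leaves open whether some planar ferromagnet, perhaps random or aperiodic, is more singular than Onsager's.

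Our first result shows that none is.

\begin{theorem}\label{thm:var}
For every planar ferromagnet and every $a\in\R^E$,
\[
\Var\Big(\sum_{e}a_e\sigma_e\Big)\le C\log(2n)\sum_e\frac{a_e^2}{\tanh^2(2J_e)}.
\]
In particular, $\Var(\sum_eJ_e\sigma_e)\le C\log(2n)\sum_e(J_e+\frac12)^2$.
\end{theorem}

Our second result does not involve the size of the graph. Let $F(\beta):=\frac1n\log Z(G,\beta J)$, so that $F'$ is the energy per edge up to sign, and let $\overline{J^2}:=\frac1n\sum_eJ_e^2$.

\begin{theorem}\label{thm:lip}
For every planar ferromagnet, every $\beta>0$ and $0<h\le\frac14\min(\beta,1)$,
\[
0\le F'(\beta+h)-F'(\beta)\le C\big(1+\overline{J^2}+\beta^{-2}\big)\,h\log\frac1h .
\]
Any pointwise limit of such functions $F$, with $\overline{J^2}$ bounded, is continuously differentiable and obeys the same estimate.
\end{theorem}

The square lattice shows that the logarithm cannot be improved in either theorem. Both are deduced in Section~\ref{sec:heat} from an inequality for energy correlations. Define a symmetric matrix with entries in $[0,1]$ by
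\[
M_{ef}:=c_ec_f\Cov(\sigma_e,\sigma_f)\quad(e\ne f),\qquad M_{ee}:=0.
\]

\begin{theorem}\label{thm:conv}
For every planar ferromagnet and all edges $o\neq e$,
\[
\sum_fM_{of}^2\le16\qquad\text{and}\qquad\sum_fM_{of}M_{fe}\le C\,M_{oe}\log\frac2{M_{oe}} .
\]
\end{theorem}

We point out three consequences. Firstly, the specific heat exponent satisfies $\alpha\le0$ in every thermodynamic limit of planar ferromagnets with $\overline{J^2}$ bounded, and no such limit has a latent heat. This covers periodic graphs, with a constant independent of the period, as well as Penrose tilings and quenched random planar maps. Sharp results were available for isoradial and periodic graphs, and more generally under geometric hypotheses on an s-embedding; see \cite{CS,Che,Mah,CW}. We make no hypothesis of this kind.

Secondly, Theorem~\ref{thm:lip} applies to the random-bond ferromagnet on $\Z^2$ with any stationary ergodic law of finite second moment. The bound $\alpha\le0$ is what the argument of Harris \cite{Har} suggests for independent disorder, where a $\log\log$ divergence is predicted \cite{DD}. Continuity of the energy was proved for independent disorder by Aizenman and Wehr \cite{AW}, with quantitative versions in \cite{DHP}, and for amenable transitive graphs by Raoufi \cite{Rao}. Weak disorder has recently been studied at criticality in \cite{OAI}. To our knowledge, no bound with the exponent $\alpha=0$ was known for disorder of arbitrary strength. We do not prove the $\log\log$ law.

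Finally, if $J\le1$ and $\beta$ is bounded away from $0$, the probability of any event has $\beta$-derivative $O(\sqrt{n\log n})$. The critical window of an $L\times L$ box thus has width at least of order $1/(L\sqrt{\log L})$. This is a deterministic counterpart of the bound $\nu\ge1$ of \cite{CCFS}, whose proof relies on independent randomness.

The proof uses the identity $s_e^2+c_e^2=1$, which is also behind the symmetry of the spectral data in \cite{Geo}, but it does not use the spectral curve. An edge $o$ gives an embedding of the graph in a plane, and a pair $o,e$ gives an embedding in a cylinder. The terms $M_{of}M_{fe}/M_{oe}$ are proportional to areas of disjoint disks in the cylinder. We show that each time one advances a fixed distance along the cylinder, the planar image of what lies ahead is halved in size. This can happen only $O(\log(2/M_{oe}))$ times.

Primitives of products of discrete fermions go back to Smirnov \cite{Smi}. The planar embedding is an s-embedding in the sense of Chelkak \cite{Che}, of the kind constructed in \cite{KLRR}. Its projections are T-graphs \cite{KS}, and the Lorentzian point of view comes from \cite{Che,CLR}. We prove what we need about these objects. The new ingredient is the comparison of the plane with the cylinder in Section~\ref{sec:conv}. For electrical networks, an analogue of Theorem~\ref{thm:var} is the bound of \cite{SRS} on the entrywise absolute value of the transfer current matrix, which is proved quite differently.

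\section{Background on the Ising model}

\subsection{Correlation inequalities}
We use the Griffiths inequalities, which give $\Cov(\sigma_e,\sigma_f)\ge0$ and $\langle\sigma_e\rangle\ge\tanh J_e$, and the following strict version.

\begin{lemma}\label{lem:strict}
If $G$ is $2$-connected and $e\ne f$, then $\Cov(\sigma_e,\sigma_f)>0$.
\end{lemma}
\begin{proof}
Duplicating the spins as in \cite{Gin},
\[
Z^2\Cov(\sigma_e,\sigma_f)=\sum_\tau(1-\tau_f)\sum_\sigma\sigma_e\sigma_f\exp\Big(\sum_{e'}J_{e'}(1+\tau_{e'})\sigma_{e'}\Big),
\]
and every inner sum is nonnegative. Removing $e$ and $f$ from a cycle through both leaves two disjoint paths. The term in which $\tau=1$ on the vertices of one path and $\tau=-1$ elsewhere is positive.
\end{proof}

\subsection{Reduction to triangulations}\label{sec:red}
Draw $G$ inside a fine simple triangulation $G'$ of the sphere, so that each edge $e$ becomes a long path. Give the middle edge of this path the coupling $J_e$ and its other edges the coupling $T$. Give all remaining edges of $G'$ the coupling $1/T$. As $T\to\infty$, the joint law of the middle edge variables converges to that of $(\sigma_e)_{e\in E}$.

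All terms in Theorem~\ref{thm:conv} are nonnegative, and its constants do not depend on the graph. It therefore suffices to prove it when \emph{$G$ is a simple triangulation of the sphere and $o,e$ have no endpoint or face in common}. We assume this until Section~\ref{sec:heat}.

\subsection{Corners and quads}
A \emph{corner} is an incident pair of a vertex and a face. We draw it as a segment from the vertex to a point in the face. These segments cut the sphere into \emph{quads} $Q_f$, one for each edge $f$. Let $m_f\in Q_f$ be the midpoint of $f$. By our assumption, $Q_o$ and $Q_e$ are disjoint closed disks.

Going counterclockwise around an endpoint of $f$, the corner just before $f$ is \emph{incoming} at $f$ and the one just after is \emph{outgoing}. Each corner is incoming at exactly one edge and outgoing at exactly one edge. Label the endpoints of $f$ by $1,2$. The sides of $Q_f$, in counterclockwise order, are then
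\[
\nu_0=\mathrm{in}_1,\qquad\nu_1=\mathrm{out}_2,\qquad\nu_2=\mathrm{in}_2,\qquad\nu_3=\mathrm{out}_1 .
\]

\section{Background on the dimer model}

\subsection{The Kasteleyn matrix}
The graph $G^\square$ has a square for each edge $f$, whose vertices correspond to the four corners of $f$. Two sides of the square, of weight $s_f$, join $\mathrm{in}_i$ to $\mathrm{out}_i$. The other two have weight $c_f$. The two vertices of $G^\square$ belonging to the same corner are joined by an edge of weight $1$. By \cite{Dub,BdT} and Kasteleyn's theorem, a Kasteleyn matrix $K$ of $G^\square$ satisfies
\begin{equation}\label{eq:bos}
|\det K|=2^{-|V|}Z^2\prod_fs_f .
\end{equation}

Index the rows and columns of $K$ by corners, and choose the signs so that the edges of weight $1$ contribute the identity. The product of the signs around each square is $-1$, so
\[
K=I-U,\qquad U=\sum_fE_f^+R_f(E_f^-)^T,\qquad R_f:=\begin{pmatrix}s_f&-c_f\\c_f&s_f\end{pmatrix}.
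\]
Here the two columns of $E_f^-$ (resp., $E_f^+$) are, up to sign, the coordinate vectors of $\mathrm{in}_1,\mathrm{in}_2$ (resp., $\mathrm{out}_1,\mathrm{out}_2$). Since $R_f$ is the rotation by an angle $\phi_f\in(0,\pi/2)$, the matrix $U$ is orthogonal. We put
\[
\eps:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\mu_f:=s_fc_f\le\tfrac12,\qquad\rho_{ef}:=\frac{\Cov(\sigma_e,\sigma_f)}{4s_es_f},
\]
so that $M_{ef}=4\mu_e\mu_f\rho_{ef}$ for $e\neq f$. We will use the identity $B\eps B^T=(\det B)\eps$ for $2\times2$ matrices.

\subsection{Solutions}
For a real function $x$ on corners, let $x_f:=(E_f^-)^Tx\in\R^2$. We call $x$ a \emph{solution at $f$} if $(E_f^+)^Tx=R_fx_f$. In that case
\begin{equation}\label{eq:eta}
x(\nu_j)=\pm\,\eta_j\cdot x_f,\qquad\eta_0:=(1,0)^T,\quad\eta_1:=(c_f,s_f)^T,\quad\eta_{j+2}:=\eps\eta_j,
\end{equation}
with signs that do not depend on $x$. Define $[x,x']_f:=-\det(x_f,x'_f)$.

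A \emph{pair} $X=(x_1,x_2)$ is a matrix with two columns. We write $X(\nu)$ for its row at the corner $\nu$, and put $X_f:=(E_f^-)^TX$ and $[X]_f:=-\det X_f$. The pair
\[
X^o:=K^{-1}E_o^+
\]
consists of solutions at every edge other than $o$. The following is a form of the standard determinantal formula for energy correlations (cf.~\cite{CCK}).

\begin{proposition}\label{prop:cov}
For $f\ne o$,
\[
[X^o]_f=\rho_{of}>0,\qquad R_oX^f_o=-(R_fX^o_f)^T .
\]
Moreover, there is $b_o\in[-\frac12,\frac12]$ such that $(E_o^+)^TX^o=\frac12I+b_o\eps$ and $R_oX^o_o=-\frac12I+b_o\eps$.
\end{proposition}
\begin{proof}
Since $U$ is orthogonal, $K^{-1}-\frac12I$ is antisymmetric. Let $B_{fo}:=(E_f^+)^T(K^{-1}-\frac12I)E_o^+$. Then $B_{of}=-B_{fo}^T$, and $B_{oo}=b_o\eps$ for some real $b_o$. From $K^{-1}=I+UK^{-1}$ we get $R_fX^o_f=B_{fo}-\frac12\delta_{fo}I$. This gives all the matrix identities.

Next, $\partial R_f/\partial\phi_f=\eps R_f$ and $d\phi_f=2s_f\,dJ_f$. Differentiating the logarithm of \eqref{eq:bos} in $\phi_o$ and $\phi_f$ gives
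\[
2\rho_{of}=-\tr(\eps B_{of}\eps B_{fo})=-2\det B_{fo}=2[X^o]_f ,
\]
which is positive by Lemma~\ref{lem:strict}. Differentiating only in $\phi_o$ gives $2b_o=(\langle\sigma_o\rangle-c_o)/s_o$. Since $c_o/(1+s_o)=\tanh J_o\le\langle\sigma_o\rangle\le1$, we have $|b_o|\le\frac12$.
\end{proof}

\begin{example}
Formula \eqref{eq:bos} can be checked by hand for two parallel edges, where both sides equal $2+2\cos(\phi_1-\phi_2)$. The mixed derivative of its logarithm is $1/(1+s_1s_2+c_1c_2)$. This agrees with $2\rho_{12}=\sech^2(J_1+J_2)/(2s_1s_2)$.
\end{example}

\section{Primitives}

For vectors $p,q\in\R^2$, let $p\odot q:=\frac12(pq^T+qp^T)$, so $\det(p\odot q)=-\frac14\det(p,q)^2$. For a symmetric $2\times2$ matrix $A$, write $A=vI+A^\circ$ with $\tr A^\circ=0$. In the operator norm,
\begin{equation}\label{eq:mink}
\|A\|=|v|+\|A^\circ\|,\qquad\det(A+u\eps)=u^2+v^2-\|A^\circ\|^2 .
\end{equation}
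The traceless symmetric matrices form a Euclidean plane under this norm.

\subsection{The primitive of a product}
Let $V_0,\dots,V_3$ be the vertices of $Q_f$, with $V_jV_{j+1}=\nu_j$. Divide $Q_f$ into the four triangles $T_j=V_jV_{j+1}m_f$. Define a symmetric-matrix-valued function $\Sigma$ on $Q_f$, affine on each $T_j$, by
\begin{align*}
\Sigma(V_{j+1})-\Sigma(V_j)&=(-1)^{j+1}\eta_j\eta_j^T,\\
\Sigma(m_f)-\Sigma(V_j)&=(-1)^{j+1}(\eta_{j-1}\cdot\eta_j)\,\eta_{j-1}\odot\eta_j .
\end{align*}
These conditions are consistent because $\eta_{j-1},\eta_{j+1}$ is an orthonormal basis.

If $x,y$ are solutions at $f$, set $H_{xy}:=x_f^T\Sigma y_f+\mathrm{const}$ on $Q_f$. Along any corner $\nu$, from the face to the vertex, $H_{xy}$ increases by $x(\nu)y(\nu)$. Hence these functions glue to a continuous, possibly multivalued, function on the union of the quads at which $x$ and $y$ are both solutions. For pairs $X,Y$ we get the matrix $H_{XY}=X_f^T\Sigma Y_f+\mathrm{const}$.

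\begin{lemma}\label{lem:local}
Suppose all functions below are solutions at $f$.
\begin{enumerate}
\item There is a positive area form $\omega$ on $T_j$ such that
\[
dH_{xy}\wedge dH_{x'y'}=\big([x,x']_f\,y(\nu_j)y'(\nu_j)+[y,y']_f\,x(\nu_j)x'(\nu_j)\big)\,\omega .
\]
\item If $[X]_f[Y]_f\le0$, then $\det dH_{XY}\ge0$ on every tangent vector.
\item For $a\in\partial Q_f$, we have $\det\big(H_{XY}(a)-H_{XY}(m_f)\big)=-\frac14\mu_f^2[X]_f[Y]_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write points of $T_j$ as $V_j+p(V_{j+1}-V_j)+q(m_f-V_j)$. Then
\[
d\Sigma=\pm\,\eta_j\odot\big(\eta_j\,dp+(\eta_{j-1}\cdot\eta_j)\eta_{j-1}\,dq\big),\qquad(\eta_{j-1}\cdot\eta_j)\det(\eta_{j-1},\eta_j)=\mu_f .
\]
So $\det d\Sigma=-\frac14\mu_f^2\,dq^2$, which gives (2) and (3). The same formula gives
\[
dH_{xy}\wedge dH_{x'y}=[x,x']_f\,y(\nu_j)^2\,\omega,\qquad\omega:=\tfrac12\mu_f\,dp\wedge dq .
\]
Polarize this in $y$, and add the identity obtained by exchanging the roles of $(x,x')$ and $(y,y')$. This yields (1).
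\end{proof}

We will repeatedly use the following standard facts about a continuous map from a compact oriented triangulated surface to the plane or a cylinder, which is affine with positive Jacobian on each triangle. Such a map is open on the interior. The number of preimages of a generic point is the winding number of the image of the boundary. Consequently, if these winding numbers are at most $1$, the map is injective on the interior.

\subsection{The planar embedding}
Let $\D$ be the sphere with the interior of $Q_o$ removed. Put $X:=X^o$ and $P:=H_{XX}$, a single-valued symmetric matrix on $\D$. A \emph{frame} is an element $g\in SL_2(\R)$. Replacing $X$ by $Xg$ preserves $[X]_f$ and replaces $P$ by $g^TPg$. For a unit vector $p\in\R^2$, let
\[
\xi:=p^TPp,\qquad\zeta:=(\eps p)^TPp .
\]

\begin{proposition}\label{prop:plane}
\leavevmode
\begin{enumerate}
\item $\diam P(\D)\le1$. In particular, $|X(\nu)|\le1$ for every corner $\nu$.
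\item $\det(P(a)-P(a'))\le0$ for all $a,a'\in\D$.
\item $\sum_fM_{of}^2\le16$.
\item In any frame and for any $p$, each interior point $a$ of $\D$ is joined to $\partial Q_o$ by a simple path on which $\xi=\xi(a)$ and $\zeta\le\zeta(a)$, and by one on which $\xi=\xi(a)$ and $\zeta\ge\zeta(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $[X]_f>0$, no row $X(\nu)$ vanishes. By Lemma~\ref{lem:local}(1), $d\xi\wedge d\zeta=\rho_{of}(X(\nu)p)^2\omega$. This is positive everywhere for all but finitely many $p$. For such $p$, the map $(\xi,\zeta)$ is open on the interior of $\D$. It is injective there because a closed quadrilateral has winding numbers at most $1$.

It follows that $\xi$ attains its extrema on $\partial Q_o$, and by continuity this holds for all $p$. By Proposition~\ref{prop:cov}, each side of $P(\partial Q_o)$ has norm $\frac14+b_o^2\le\frac12$. This proves (1).

For generic $p$, the paths in (4) are preimages of vertical segments. For other $p$, take a Hausdorff limit of these paths. It is a connected subset of the polyhedron $\{\xi=\xi(a),\ \zeta\le\zeta(a)\}$, or of its counterpart with $\ge$, joining $a$ to $\partial Q_o$. The polyhedron therefore contains the required path.

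In any frame, the map $P^\circ$ has Jacobian $\frac12\rho_{of}|X(\nu)|^2\omega>0$, so it too is injective on the interior. A definite matrix is scalar in some frame, and (2) follows.

By Lemma~\ref{lem:local}(3) and \eqref{eq:mink}, $P^\circ(\partial Q_f)$ stays at distance at least $\frac12\mu_f\rho_{of}$ from $P^\circ(m_f)$. So the image of the interior of $Q_f$ contains an open disk of this radius. These disks are disjoint and lie in a disk of radius $1$, whence $\sum_f\mu_f^2\rho_{of}^2\le4$. Since $M_{of}\le2\mu_f\rho_{of}$, we get (3).
\end{proof}

\section{The cylinder}

Let $\A$ be the annulus obtained from $\D$ by removing the interior of $Q_e$. Write $\rho:=\rho_{oe}$ and $B:=R_oX^e_o$, so $\det B=-\rho$. Define
\[
Y:=X^eB^{-1}\eps,\qquad\Phi:=H_{XY}=\Psi+u\eps,
\]
where $\Psi$ is symmetric and $u$ is scalar. Note that $[Y]_f=-\rho_{ef}/\rho<0$.

A frame $g$ acts by $(X,Y)\mapsto(Xg,Yg)$. It fixes $u$ and replaces $\Psi$ by $g^T\Psi g$. We write $v_g:=\frac12\tr(g^T\Psi g)$, and $\diam_g$ for the diameter in the norm $\|g^T\cdot g\|$.

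\begin{lemma}\label{lem:bdry}
The function $\Psi$ is single-valued. Counterclockwise, $u$ increases by $\frac14$ along each side of $Q_o$ and decreases by $\frac14$ along each side of $Q_e$. Moreover, $\diam_I\Psi(\partial Q_o)\le2$, and there is a frame $g_*$ with $\|g_*\|\le\sqrt{2/\rho}$ and $\diam_{g_*}\Psi(\partial Q_e)\le2$.
\end{lemma}
\begin{proof}
The counterclockwise increment of $\Phi$ along a side $\nu$ is $\pm X(\nu)^TY(\nu)$, so that of $u$ is $\mp\frac12\det(X(\nu),Y(\nu))$. Here and below the upper sign is for outgoing corners.

We have $R_oY_o=\eps$. By Proposition~\ref{prop:cov}, each side $\nu$ of $Q_o$ therefore has a unit row vector $w$ with
\[
X(\nu)=w(\pm\tfrac12I+b_o\eps),\qquad Y(\nu)=w\eps .
\]
The vectors $w$ for the two outgoing corners are orthonormal, as are those for the two incoming corners. Hence the total increment of $\Phi$ is $\eps$. Since $\det(w,w\eps)=-1$, each side contributes $\frac14$ to $u$. The increment of $\Psi$ along each side has norm at most $1$.

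Let $S:=\diag(1,-1)$ and $g_*:=\sqrt\rho\,(B^T)^{-1}S$. This matrix has determinant $1$. The rows of $B$ have length at most $1$ by Proposition~\ref{prop:plane}(1) applied to $X^e$, so $\|g_*\|=\|B\|/\sqrt\rho\le\sqrt{2/\rho}$. Using $R_eX_e=-B^T$, we find on the sides of $Q_e$ that
\[
X(\nu)g_*=-\rho^{1/2}\,wS,\qquad Y(\nu)g_*=-\rho^{-1/2}\,w(\pm\tfrac12I+b_e\eps)\eps S
\]
for unit vectors $w$. The claims about $Q_e$ follow in the same way.
\end{proof}

For $f\ne o,e$, define $r_f>0$ by
\begin{equation}\label{eq:r}
r_f^2:=\frac{\mu_f^2\rho_{of}\rho_{ef}}{4\rho}=\frac{M_{of}M_{fe}}{16M_{oe}} .
\end{equation}
Call two frames $g,g'$ \emph{neighbors} if $\|g^{-1}g'\|\le3$. This relation is symmetric.

\begin{proposition}\label{prop:cyl}
Let $g$ be any frame.
\begin{enumerate}
\item The map $(v_g,u):\A\to\R\times\R/\Z$ is a homeomorphism onto the closed region between two disjoint graphs over $\R/\Z$. The lower graph is the image of $\partial Q_o$ and the upper one is the image of $\partial Q_e$.
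\item Along level curves of $v_g$, we have $\|g^Td\Psi\,g\|\le|du|$.
\item For $t\in\R$ and $l>0$, the sum of $\pi r_f^2$ over all $f$ with $|v_g(m_f)-t|\le l$ is at most $2l+1$.
\item $\det(\Psi(a)-\Psi(a'))\ge-81$ for all $a,a'\in\A$.
\item If $g'$ is a neighbor of $g$ and $v_g(a')\ge v_g(a)+100$, then $v_{g'}(a')>v_{g'}(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lemma~\ref{lem:local}(1) gives
\[
dv_g\wedge du=\tfrac14\Big(\rho_{of}|Y(\nu)g|^2+\frac{\rho_{ef}}\rho|X(\nu)g|^2\Big)\omega>0 .
\]
By Lemma~\ref{lem:bdry}, $\partial Q_o$ and $\partial Q_e$ map to graphs $v=G_o(u)$ and $v=G_e(u)$. A generic point $(v,u)$ has $\mathbf 1_{v<G_e(u)}-\mathbf 1_{v<G_o(u)}$ preimages. So $G_o\le G_e$, and the interior of $\A$ maps injectively into $\{G_o<v<G_e\}$. As $u$ takes every value in the interior of $\A$, we have $G_o<G_e$ everywhere. This proves (1).

Part (2) follows from Lemma~\ref{lem:local}(2) and \eqref{eq:mink}.

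By Lemma~\ref{lem:local}(3) and \eqref{eq:mink}, the image of $Q_f$, lifted to $\R^2$, contains the open disk of radius $r_f$ about the image of $m_f$. By (1), these disks are embedded in the cylinder and disjoint. Hence $r_f\le\frac12$, and (3) follows by comparing areas.

For (4), suppose that the determinant is negative. Choose a frame in which $\Psi(a)-\Psi(a')$ is traceless, so that $a,a'$ lie over the same circle $\{v=t\}$, and follow this circle from $a$ to $a'$. By (2), the arcs within the image of $\A$ change $\Psi$ by a total of at most $1$ in norm. Each graph has four linear pieces, so there are at most four gaps between these arcs. The two ends of a gap lie on the same boundary component. The increment of $\Psi$ across the gap is traceless, so its norm is $|\det|^{1/2}$. This quantity does not depend on the frame, and is at most $2$ by Lemma~\ref{lem:bdry}. Thus $\Psi(a)-\Psi(a')$ has norm at most $9$.

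For (5), it follows from (4) that $g^T(\Psi(a')-\Psi(a))g$ has one eigenvalue at least $100$ and the other at least $-1$. In the frame $g'$ its trace is at least $100/9-9>0$.
\end{proof}

\section{The convolution inequality}\label{sec:conv}

In this section we prove Theorem~\ref{thm:conv}. Let
\[
L:=200^4,\qquad D_g(t):=Q_e\cup\{a\in\A:v_g(a)\ge t\}.
\]
The main step is the following comparison of the two embeddings.

\begin{proposition}\label{prop:halve}
Suppose that $v_g\le t$ on $\partial Q_o$, that $v_g\ge t+L$ on $\partial Q_e$, and that $\diam_gP(D_g(t))\le\delta$. Then $g$ has a neighbor $g'$ with $\diam_{g'}P(D_g(t+L))\le\delta/2$.
\end{proposition}

This follows at once from the next two lemmas. In their proofs we replace $(X,Y)$ by $(Xg,Yg)$ and drop $g$ from the notation.

\begin{lemma}\label{lem:thin}
Under the hypotheses of Proposition~\ref{prop:halve}, all $a,a'\in D_g(t+L)$ satisfy
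\[
|\det(P(a')-P(a))|^{1/2}\le\delta/100 .
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:cyl}(1), the band $\{t\le v\le t+L\}$ is an annulus, bounded by the loops $\gamma^-=\{v=t\}$ and $\gamma^+=\{v=t+L\}$. By Proposition~\ref{prop:cyl}(2), $\Psi$ varies by at most $1$ on each of them. Fix a point on each loop and let $A$ be the increment of $\Psi$ from the point on $\gamma^-$ to the point on $\gamma^+$. By Proposition~\ref{prop:cyl}(4), the eigenvalues of $A$ are at least $L$ and $-1$. Let $p_0$ be a unit eigenvector for the larger one. Call a unit vector $p$ \emph{good} if $|p\cdot p_0|\ge L^{-1/4}$. For good $p$,
\begin{equation}\label{eq:gap}
\min_{\gamma^+}p^T\Psi p-\max_{\gamma^-}p^T\Psi p\ge\sqrt L-3 .
\end{equation}

Let $N:=P(a')-P(a)$. By Proposition~\ref{prop:plane}(2), we may assume $\det N<0$. Then $N=\kappa\,(\eps p)\odot(\eps\tilde p)$ for unit vectors $p,\tilde p$, and $|\kappa|\le2\|N\|\le2\delta$. If neither vector is good, then $|\det(p,\tilde p)|\le2L^{-1/4}$, so $|\det N|^{1/2}\le2\delta L^{-1/4}=\delta/100$.

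Assume therefore that $p$ is good, and define $\xi,\zeta$ using $p$. Since $p^TNp=0$, the points $a,a'$ have the same value $\xi_0$ of $\xi$. After exchanging them if necessary,
\[
|\det N|^{1/2}=\zeta(a')-\zeta(a)>0 .
\]

\emph{Step 1: two loops.} Choose generic numbers $\lambda_1>0>\lambda_2$ with $\sqrt L/8\le\delta|\lambda_i|\le\sqrt L/4$. Put $z_i:=Yp-\lambda_iXp$ and
\[
h_i:=p^T\Psi p-\lambda_i(\xi-\xi_0),\qquad k_i:=(\eps p)^T\Psi p+u-\lambda_i\zeta .
\]
Up to constants, $h_i=H_{Xp,\,z_i}$ and $k_i=H_{X\eps p,\,z_i}$. Hence
\[
dh_i\wedge dk_i=\rho_{of}\,z_i(\nu)^2\,\omega .
\]
As $\lambda_i$ is generic, $z_i(\nu)$ vanishes only if $X(\nu)p=Y(\nu)p=0$. In that case $h_i$ is constant on the corresponding triangle.

On the band we have $|\lambda_i(\xi-\xi_0)|\le\sqrt L/4$. By \eqref{eq:gap}, there is a number $\tau$ such that, for both $i$, we have $h_i<\tau$ on $\gamma^-$ and $h_i>\tau$ on $\gamma^+$. We take $\tau$ different from the values of $h_1,h_2$ at all vertices of triangles. Let $\gamma_i$ be the level set $\{h_i=\tau\}$ in the band. It is a nonempty union of disjoint simple loops.

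Orient these loops with $\{h_i>\tau\}$ on the right. Then $k_i$ is strictly increasing along them. The increment of $k_i$ around a loop equals that of $u$, which is $0$ or $\pm1$, so it must be $1$. Thus every loop goes around the annulus, and all of them have $\{h_i>\tau\}$ on the same side. So there is only one. We conclude that \emph{$\gamma_i$ is a single loop separating $\gamma^-$ from $\gamma^+$, along which $k_i$ has total variation $1$}. Furthermore, $h_1=h_2$ wherever $\xi=\xi_0$, so
\begin{equation}\label{eq:same}
\gamma_1\cap\{\xi=\xi_0\}=\gamma_2\cap\{\xi=\xi_0\}.
\end{equation}

\emph{Step 2: comparing the loops.} By Proposition~\ref{prop:plane}(4), there are simple paths in $\{\xi=\xi_0\}$ from $a$ and from $a'$ to $\partial Q_o$, with $\zeta\le\zeta(a)$ on the first and $\zeta\ge\zeta(a')$ on the second. We stop them when they first reach $\partial Q_o$. They are disjoint, and both meet $\gamma_1$. Let $a_1,a_1'$ be their last points on $\gamma_1$. By \eqref{eq:same}, these are also their last points on $\gamma_2$.

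For each $i$, choose an arc of $\gamma_i$ from $a_1$ to $a_1'$, and let $\Delta_i$ denote increments along it. Together with the final portions of the two paths, this arc forms a simple arc in $\A$ with both ends on $\partial Q_o$. Such an arc is homotopic to a subarc of $\partial Q_o$, so the increment of $u$ along it is at most $1$ in absolute value. The final portions do not depend on $i$, and therefore $|\Delta_1u-\Delta_2u|\le2$. By Step 1, $|\Delta_ik_i|\le1$. Since $\Psi$ and $\zeta$ are single-valued,
\[
(\lambda_1-\lambda_2)\big(\zeta(a_1')-\zeta(a_1)\big)=\Delta_1u-\Delta_2u-\Delta_1k_1+\Delta_2k_2\le4 .
\]
Hence $\zeta(a')-\zeta(a)\le\zeta(a_1')-\zeta(a_1)\le16\delta/\sqrt L\le\delta/100$.
\end{proof}

\begin{lemma}
Let $\mathcal S$ be a set of symmetric matrices of diameter at most $\delta$, with $|\det(A-A')|\le\theta^2\delta^2$ for all $A,A'\in\mathcal S$, where $\theta=1/100$. Then $\diam_{g'}\mathcal S\le\delta/2$ for some neighbor $g'$ of $I$.
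\end{lemma}
\begin{proof}
If $\diam\mathcal S\le\delta/2$, take $g'=I$. Otherwise, after a translation and a rotation, $\mathcal S$ contains $0$ and $N=\diag(n_1,n_2)$ with $|n_1|>\delta/2$. Then $|n_2|\le2\theta^2\delta$. For $A\in\mathcal S$,
\[
n_1A_{22}+n_2A_{11}=\det A+\det N-\det(A-N).
\]
So $|A_{22}|\le10\theta^2\delta$ and $A_{12}^2=A_{11}A_{22}-\det A\le11\theta^2\delta^2$. With $g'=\diag(\frac13,3)$ we get
\[
\|g'^TAg'\|\le(\tfrac19+4\theta+90\theta^2)\delta\le\delta/4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The first inequality is Proposition~\ref{prop:plane}(3). By \eqref{eq:r}, the second says that $\sum_fr_f^2\le C\log(2/M_{oe})$.

We construct frames $g_0,\dots,g_\ell$ and points $a_0,\dots,a_\ell\in\A$, with $\ell\le C\log(2/M_{oe})$, such that $g_0=I$, $a_0\in\partial Q_o$, $g_\ell=g_*$, $a_\ell\in\partial Q_e$, and
\begin{equation}\label{eq:chain}
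g_{j+1}\text{ is a neighbor of }g_j,\qquad v_{g_j}(a_{j+1})\le t_j+2L,\qquad\text{where }t_j:=v_{g_j}(a_j).
\end{equation}
Let $a_0$ maximize $v_I$ on $\partial Q_o$. In the first part of the construction we maintain the conditions
\begin{equation}\label{eq:inv}
v_{g_j}\le t_j\text{ on }\partial Q_o,\qquad\diam_{g_j}P(D_{g_j}(t_j))\le2^{-j}.
\end{equation}
They hold for $j=0$ by Proposition~\ref{prop:plane}(1).

Suppose that $v_{g_j}>t_j+2L$ on $\partial Q_e$. Let $g_{j+1}$ be the neighbor given by Proposition~\ref{prop:halve}, and let $a_{j+1}$ be any point with $v_{g_j}(a_{j+1})=t_j+2L$. By Proposition~\ref{prop:cyl}(5), every point with $v_{g_j}\le t_j+L$ has $v_{g_{j+1}}<t_{j+1}$. This applies in particular to $\partial Q_o$, and it shows that $D_{g_{j+1}}(t_{j+1})\subset D_{g_j}(t_j+L)$. So \eqref{eq:inv} holds for $j+1$.

Each set $D_{g_j}(t_j)$ contains $Q_e$. By Lemma~\ref{lem:local}(3), $P(Q_e)$ has diameter at least $\frac12\mu_e\rho\ge\frac14M_{oe}$ in every frame. The process therefore stops at some $j\le\log_2(4/M_{oe})$, when a point $a_*\in\partial Q_e$ has $v_{g_j}(a_*)\le t_j+2L$. Since $\rho\ge M_{oe}$, we have $\|g_j^{-1}g_*\|\le3^j\sqrt{2/M_{oe}}$. By the singular value decomposition, we can pass from $g_j$ to $g_*$ through at most $C\log(2/M_{oe})$ successive neighbors. Taking $a_*$ as the point at each of these steps completes the construction.

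Now let $a\in\A$, and put $d_j:=v_{g_j}(a)-t_j$. By Lemma~\ref{lem:bdry} and Proposition~\ref{prop:cyl}(1), $d_0\ge-2$ and $d_\ell\le2$. Let $j$ be the largest index with $d_j\ge-2$. If $j=\ell$, then $|d_j|\le2$. If $j<\ell$, then $v_{g_{j+1}}(a)<v_{g_{j+1}}(a_{j+1})$. In that case Proposition~\ref{prop:cyl}(5) and \eqref{eq:chain} give
\[
v_{g_j}(a)<v_{g_j}(a_{j+1})+100\le t_j+3L .
\]
So the $\ell+1$ sets $\{|v_{g_j}-t_j|\le3L\}$ cover $\A$. By Proposition~\ref{prop:cyl}(3),
\[
\pi\sum_fr_f^2\le(\ell+1)(6L+1)\le C\log(2/M_{oe}).\qedhere
\]
\end{proof}

\section{The specific heat}\label{sec:heat}

From here on, $(G,J)$ is an arbitrary planar ferromagnet. By Section~\ref{sec:red}, Theorem~\ref{thm:conv} holds for it.

\begin{proof}[Proof of Theorem~\ref{thm:var}]
The matrix $M$ is symmetric with nonnegative entries, so $\Lambda:=\|M\|$ is an eigenvalue with a nonnegative unit eigenvector $w$. For $t\ge0$ we have $t\log(2/t)\le t\log(2n)+1/n$. Theorem~\ref{thm:conv} gives
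\[
\Lambda^2=w^TM^2w\le16+C\sum_{o\ne e}w_ow_e\Big(M_{oe}\log(2n)+\frac1n\Big)\le16+C\Lambda\log(2n)+C .
\]
Hence $\Lambda\le C\log(2n)$. The covariance matrix of $(c_e\sigma_e)_{e\in E}$ differs from $M$ by a diagonal matrix with entries in $[0,1]$. This proves the first inequality. The second follows from $J/\tanh(2J)\le J+\frac12$.
\end{proof}

To remove the dependence on $n$, we cut the graph into small pieces.

\begin{lemma}\label{lem:cut}
For every $r\ge1$, there is a planar graph $G_r$ with the same edges as $G$, whose components have at most $r$ edges each, such that for all $\beta\ge0$,
\[
0\le\log Z(G_r,\beta J)-\log Z(G,\beta J)\le Cn/\sqrt r .
\]
\end{lemma}
\begin{proof}
Replace each vertex of degree $d\geq1$ by a path of $d$ vertices, one for each incident edge in cyclic order. This gives a planar graph of maximum degree $3$ with $2n$ nonisolated vertices. By \cite[Theorem 2]{LT}, it has a set of at most $Cn/\sqrt r$ vertices whose removal leaves components with at most $r$ vertices. Delete the path edges incident to this set and contract the other path edges.

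The result $G_r$ has components with at most $r$ edges. It is obtained from $G$ by at most $Cn/\sqrt r$ operations, each of which splits a vertex in two. A splitting multiplies $Z$ by a factor in $[1,2]$, because the two new spins agree with probability at least $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Let $F_r(\beta):=\frac1n\log Z(G_r,\beta J)$. Applying Theorem~\ref{thm:var} to each component of $G_r$, we get
\[
F_r''\le C\log(2r)\big(\overline{J^2}+\beta^{-2}\big)\qquad\text{on }[\beta-h,\beta+2h].
\]
Since $F$ is convex, Lemma~\ref{lem:cut} gives
\begin{align*}
0\le h\big(F'(\beta+h)-F'(\beta)\big)&\le F(\beta+2h)-F(\beta+h)-F(\beta)+F(\beta-h)\\
&\le Ch^2\log(2r)\big(\overline{J^2}+\beta^{-2}\big)+C/\sqrt r .
\end{align*}
Taking $r=\lceil h^{-4}\rceil$ proves the estimate. Along a sequence with $\overline{J^2}$ bounded, the functions $F'$ are bounded and locally equicontinuous. This gives the statement about limits.
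\end{proof}

\begin{remark}
For the square lattice, Onsager's formula \cite{Ons} shows that $F'(\beta_c+h)-F'(\beta_c)$ is of order $h\log(1/h)$ in the thermodynamic limit. So Theorem~\ref{thm:lip} is sharp. If $\log(2n)$ in Theorem~\ref{thm:var} could be replaced by a nondecreasing function that is $o(\log n)$, the proof above would give $o(h\log(1/h))$. So Theorem~\ref{thm:var} is sharp as well.
\end{remark}

\begin{remark}
An Ising model in a torus, as in \cite{Geo}, lifts to a periodic model in the plane, whose free energy is a limit of free energies of planar ferromagnets. Suppose its specific heat per edge is asymptotic to $A\log(1/|\beta-\beta_c|)$, and normalize $J$ so that $\beta_c=1$. Then Theorem~\ref{thm:lip} gives $A\le C(1+\overline{J^2})$, whatever the Newton polygon, the spectral curve and the point of its Prym variety.
\end{remark}

\end{document}
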